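# Darboux dressing and the blow-up threshold in Ishimori's magnet model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The gauge matrix of the hyperbolic-elliptic Ishimori magnet is shown to obey an explicit two-sided bound up to the energy $8\pi$. Consequently all smooth solutions with zero topological charge and energy below $8\pi$ are global, and this constant is sharp. Every solution whose energy exceeds the topological minimum by less than $8\pi$ is a Darboux dressing of such a global solution, and it blows up exactly when the dressing matrix does. The focusing Davey–Stewartson II equation is solved globally for all $L^2$ data with mass below that of the lump.

**1.** We study Ishimori's magnet [1] in its hyperbolic-elliptic form (the model MI-II):
$$
S_t=S\wedge\Box S+u_yS_x+u_xS_y,\qquad \Delta u=2J,\qquad J=S\cdot(S_x\wedge S_y). \tag{1}
$$
Here $S(x,y,t)$ is a unit vector in $\mathbb R^3$, $\Box=\partial_x^2-\partial_y^2$, and $\nabla u=2\nabla\Delta^{-1}J$. The topological charge and the energy are
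$$
Q=\frac1{4\pi}\int J\,dx\,dy,\qquad E=\frac12\int|\nabla S|^2dx\,dy\ \ge\ 4\pi|Q|. \tag{2}
$$

Let $\mathcal H$ be the class of unit vector fields with $\nabla S\in H^9(\mathbb R^2)$. By [2, Theorem 1.1], each $S_0\in\mathcal H$ generates a unique maximal solution on an open interval $I\ni0$, with $\nabla S\in C(I;H^9)$ and $\partial_t^nS\in C(I;H^{10-2n})$ for $n=1,2,3$. If $I$ has a finite end $T$, then $\nabla S\notin L^4_{x,y,t}$ between the times $0$ and $T$. We then say that $S$ blows up.

The model is gauge equivalent [3] to the focusing Davey–Stewartson II equation
$$
iq_t+\Box q+4qL|q|^2=0,\qquad L=\partial\bar\partial^{-1}+\bar\partial\partial^{-1}, \tag{3}
$$
where $z=x+iy$ and $\partial=\partial_z$. Darboux transformations were applied to (1) in [4–6]. In particular, Gutshabash [5] computed the gauge matrix and obtained the dressing relations
$$
\tilde S=KSK^{-1},\qquad \tilde u=u-2\ln\det K, \tag{4}
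$$
with $K$ left to be found from further differential equations. These relations do not tell which solutions can be reached, or when the dressed field is regular.

Global regularity for (1) is known for small data [7, 2, 8]. The defocusing counterpart of (3) is globally solvable for data of any size [9, 10], whereas the $L^2$ theory of (3) itself is local or assumes small mass [11, 12]. Explicit singular solutions of (3) were found by Ozawa [13], with mass $\|q\|_2^2=\pi$, and by Taimanov [14]. As noted in [15], the masses of all known examples are multiples of $\pi$. To our knowledge, the least mass or energy needed for blow-up has not been determined.

Our goal is to prove the following four statements. Below $\|\cdot\|$ is the norm of $L^2(\mathbb R^2)$.

**Theorem A.** *If $S_0\in\mathcal H$, $Q=0$ and $E<8\pi$, then $I=\mathbb R$ and*
$$\|\nabla S\|_{L^4(\mathbb R^3)}\le CE^{1/2}(1-E/8\pi)^{-2}.$$

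**Theorem B.** *Let $S_0\in\mathcal H$, $Q\ge0$ and $E-4\pi Q<8\pi$. There are a global solution $S^0$ with charge $0$ and energy $E-4\pi Q$, and a solution $\Psi$ of its associated linear system (12), such that on $I$ we have $\det\Psi>0$ and*
$$S=KS^0K^{-1},\qquad K=\Psi^{-1}.$$
*If $T$ is a finite end of $I$, then $\Psi$ extends continuously to $t=T$ and $\det\Psi(\cdot,T)$ has a zero.*

Negative charges reduce to this case by the reflection $y\to-y$.

**Theorem C.** *For every small $\eta>0$ there are data in $\mathcal H$ which blow up and have $Q=0$, $E=8\pi+\eta$, and others with $Q=\pm1$, $E=4\pi+\eta$. For $|Q|\ge2$ blow-up occurs at $E=4\pi|Q|$. Thus the infimum of the blow-up energies is $8\pi$ for $Q=0$ and $4\pi|Q|$ otherwise.*

**Theorem D.** *If $q_0\in L^2$ and $\theta=\|q_0\|^2/\pi<1$, then (3) has a unique global solution $q\in C(\mathbb R;L^2)\cap L^4(\mathbb R^3)$ with $q(0)=q_0$. It scatters in $L^2$, and $\|q\|_{L^4(\mathbb R^3)}\le C(1-\theta)^{-2}\|q_0\|$.*

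Hence Ozawa's solution has the least possible blow-up mass.

We use the standard local theory of (3) [11]. Solutions in $C_tL^2\cap L^4_{x,y,t}$ exist locally, are unique and conserve mass. The existence time is uniform on compact subsets of $L^2$, and a finite global $L^4$ norm implies scattering.

**2.** We begin with some identities at a fixed time and with the simplest example.

Write quaternions as $a+bj$ with $a,b\in\mathbb C$, so that $jc=\bar cj$ for $c\in\mathbb C$. In the usual $2\times2$ matrix realization, $\det\Psi=|\Psi|^2$. Vectors are identified with imaginary quaternions. The operators $\partial,\bar\partial$ contain $i$ acting from the left, so $\partial j=j\bar\partial$.

For a nowhere vanishing quaternion function $\Phi$ put
$$
S=\Phi^{-1}i\Phi,\qquad u=4\ln|\Phi|,\qquad d\Phi\,\Phi^{-1}=\alpha+\beta j, \tag{5}
$$
where $\alpha,\beta$ are complex 1-forms. Differentiation gives
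$$
dS=2\Phi^{-1}i\beta j\Phi,\qquad d\alpha=-\beta\wedge\bar\beta. \tag{6}
$$
Suppose that $\Phi$ satisfies the Dirac equation
$$
\bar\partial\Phi=qj\Phi \tag{7}
$$
with a complex potential $q$. This equation is invariant under right multiplication of $\Phi$ by constant quaternions. Write $\partial\Phi=(A+rj)\Phi$. The spatial parts of the forms are then $\alpha=A\,dz$ and $\beta=r\,dz+q\,d\bar z$, and $A=u_z/2$. From (6),
$$
|\nabla S|^2=8(|q|^2+|r|^2),\qquad \Delta\ln|\Phi|^2=J=4(|r|^2-|q|^2). \tag{8}
$$
Therefore
$$
8\|q\|^2=E-4\pi Q,\qquad 8\|r\|^2=E+4\pi Q. \tag{9}
$$
If $E<\infty$, the divergence theorem also gives
$$
\frac1{2\pi}\int_0^{2\pi}\ln|\Phi(\rho e^{i\varphi})|\,d\varphi=(Q+o(1))\ln\rho,\qquad\rho\to\infty. \tag{10}
$$

For example, $\Phi=z+j$ gives the static vortex with $Q=1$ and $E=4\pi$. Here $q=0$, and $r=-(1+|z|^2)^{-1}$ is the lump of (3), whose mass is $\pi$.

**3.** We now include time. The two lemmas of this section express the known gauge equivalence [3, 2]. We derive them because the exact constants matter. Consider, along with (7),
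$$
\Phi_t=i\Box\Phi-4iqj\partial\Phi+2iV\Phi. \tag{11}
$$

**Lemma 1.** *Let $\Phi$ vanish nowhere and satisfy (7) at each time. The field (5) solves (1) if and only if (11) holds with some complex function $V$. In that case*
$$\bar\partial V=2\partial|q|^2,\qquad iq_t+\Box q+2(V+\bar V)q=0.$$

*Proof.* Represent tangent vectors as $\Phi^{-1}cj\Phi$ with $c\in\mathbb C$. Then $S\wedge$ multiplies $c$ by $i$, and the covariant derivatives are $\partial-A$ and $\bar\partial+\bar A$. Denote the $dt$-components of $\alpha,\beta$ by $\alpha_t,\beta_t$. The first equation of (1) becomes
$$
\beta_t=2i\big[(\partial-A)r+(\bar\partial+\bar A)q\big]+4i(Ar-\bar Aq).
$$
By (7), the right side of (11) equals $2iB\Phi$, where $B=\partial^2-qj\partial+q_{\bar z}j+V$. Moreover
$$
(B\Phi)\Phi^{-1}=(A_z+A^2+q\bar r-r\bar q+V)+(r_z+Ar+q_{\bar z}-\bar Aq)j.
$$
So the $j$-part of (11) is the first equation of (1), and the complex part defines $V$. The second equation of (1) follows from (8).

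Now differentiate (7) in $t$ and use $\partial(j\Phi)=-\bar q\Phi$:
$$
q_tj\Phi=2i(\bar\partial+qj)B\Phi=2i\big(V_{\bar z}-2\partial|q|^2\big)\Phi+2i\big(q_{zz}+q_{\bar z\bar z}+(V+\bar V)q\big)j\Phi.
$$
It remains to note that $\Phi$ and $j\Phi$ are independent over $\mathbb C$. ∎

Call a function *tempered* if it is bounded by a power of $2+|z|$, uniformly on compact time intervals.

**Lemma 2.** *The solution with data $S_0\in\mathcal H$ has the form (5) on $I$, where $\Phi$ solves (7), (11) with $V=2\partial\bar\partial^{-1}|q|^2$. Both $\Phi$ and $\Phi^{-1}$ are tempered, and $q\in C(I;H^9)$ solves (3). One may take as $\Phi(0)$ any tempered nowhere vanishing solution $\Phi_0$ of an equation (7) such that $\Phi_0^{-1}i\Phi_0=S_0$.*

*Proof.* Since $\mathbb R^2\times I$ is contractible, $S=G^{-1}iG$ with $|G|=1$. Let $ia$ be the complex part of $dG\,G^{-1}$. By (6), the spatial parts of $a$ and of $\frac12\mathrm{Im}(u_zdz)$ have the same differential $\frac12J\,dx\wedge dy$. Multiplying $G$ by a phase, we make them equal. Then $\Phi=e^{u/4}G$ satisfies (7).

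Since $J\in L^1\cap L^\infty$, we have $|u(z)-u(0)|\le C\ln(2+|z|)$, so $\Phi^{\pm1}$ are tempered. Also $A=\frac14\bar\partial^{-1}J\in L^4\cap L^\infty$ and $\nabla A\in H^9$. Leibniz's rule and induction on the number of derivatives give $q,r\in C(I;H^9)$.

Lemma 1 supplies $V$. By (6), $|\nabla\alpha_t|\le C(|\partial_tA|+|S_t||\nabla S|)$, which is in $L^4$. Thus $\nabla V\in L^4$, and the entire function $V-2\partial\bar\partial^{-1}|q|^2$ is a constant $h(t)$. We remove it by multiplying $\Phi$ by a complex factor $c(t)$ with $c'=-2ihc$.

Finally, $\Phi_0=c(z)\Phi(0)$ with $c$ complex. By (7), $c$ is entire. It is tempered and has no zeros, so it is constant and can be absorbed into $\Phi$. ∎

We call $\Phi$ the gauge matrix of $S$; its inverse plays the part of $\Omega$ in [5].

The function $\Phi(\bar z)/|\Phi(\bar z)|^2$ solves (7) with potential $r(\bar z)$. It corresponds to the reflected solution $S(\bar z),\,-u(\bar z)$ of (1). Applying Lemma 2 to that solution, we see that
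$$q'(z,t)=\kappa(t)\,r(\bar z,t)$$
also solves (3), for some $\kappa$ with $|\kappa|=1$. By (9), $E$ and $Q$ are conserved.

**4.** Let us turn to the Darboux transformation. Let $\Phi$ be a nowhere vanishing solution of (7), (11), and let $\Psi$ be a quaternion function. Then
$$(\bar\partial-qj)(\Phi\Psi)=\tfrac12\Phi(\Psi_x+S\Psi_y).$$
Suppose this vanishes, and put $\chi=\Phi\Psi_x$. We have
$$
\Phi\Psi_y=i\chi,\qquad\partial(\Phi\Psi)=(\partial\Phi)\Psi+\chi,\qquad\Phi_x\Psi_x-\Phi_y\Psi_y=2(A+qj)\chi.
$$
Equation (11) for $\Phi\Psi$ then reduces to $\Phi\Psi_t=i\Phi\Box\Psi+4iA\chi$, and $4iA=u_y+iu_x$. Thus $\Phi\Psi$ solves (7), (11) if and only if
$$
\Psi_y=S\Psi_x,\qquad\Psi_t=S\Box\Psi+u_y\Psi_x+u_x\Psi_y. \tag{12}
$$
This is the associated linear system of (1).

By Lemma 1, wherever $\Psi\ne0$ the relations (4) with $K=\Psi^{-1}$ give a new solution. The potential $q$ is unchanged, so by (9) the dressing preserves $E-4\pi Q$. Dressings of this kind are known (compare [4, 6, 14]). What is new in Theorem B is that they give all solutions, and all singularities, in the stated range.

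Let $q\in C_tH^9$ on a compact time interval and $V=2\partial\bar\partial^{-1}|q|^2$. Interior elliptic estimates for (7) show that every solution of (7), (11) obeys $|\Phi_t(z)|\le C\sup_{|\zeta-z|\le1}|\Phi(\zeta)|$. Integrate this in time and iterate. If $\Phi$ is tempered, the remainder tends to zero, and
$$
|\Phi(z,t)|\le\sum_{n\ge0}\frac{(C|t-t_0|)^n}{n!}\sup_{|\zeta-z|\le n}|\Phi(\zeta,t_0)|. \tag{13}
$$
So tempered solutions are determined by their data, and any bound $\Phi=O(|z|^\gamma)$ propagates in both directions of time.

**Lemma 3.** *Let $q\in C([0,t_0];H^9)$ solve (3), and let $\Phi$ be a tempered solution of (7), (11) with this $V$. Suppose $\Phi(0)$ has no zeros and defines $S_0\in\mathcal H$, while $\Phi(t_0)$ has a zero. Then the solution with data $S_0$ blows up no later than $t_0$.*

*Proof.* Otherwise its gauge matrix, started from $\Phi(0)$, exists on $[0,t_0]$ and has no zeros. Its potential is $q$, by uniqueness for (3). By (13) it equals $\Phi$, a contradiction. ∎

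**5.** We come to the main estimate. The absence of zeros in the next lemma is a case of the quaternionic Plücker inequality [16]. The bound (14) is of Wente type, as in [17], and the use of level sets follows [18].

**Lemma 4.** *Let $q\in C_c^\infty$ and $\theta=\|q\|^2/\pi<1$. Equation (7) has a unique solution with $\Phi\to1$ at infinity. It has no zeros, $\|r\|=\|q\|$, and*
$$
\sup|\Phi|\le(1-\theta)^{-2}\inf|\Phi|. \tag{14}
$$

*Proof.* For any solution $\Phi\not\equiv0$, consider
$$
h=\ln|\Phi|^2+\frac2\pi\int\ln|z-\zeta|\,|q(\zeta)|^2d^2\zeta.
$$
By (8) it is subharmonic where $\Phi\ne0$. It equals $-\infty$ elsewhere, so it is subharmonic on the plane. The integral term is $2\theta\ln|z|+O(1)$ at infinity, and $\Phi$ is holomorphic there.

If $\Phi\to0$, then $\Phi=O(1/|z|)$ and $h\to-\infty$, contrary to the maximum principle. The Fredholm alternative for the compact operator $\bar\partial^{-1}qj$ on continuous functions vanishing at infinity now gives existence and uniqueness.

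If $\Phi(z_0)=0$, then $h-2\ln|z-z_0|$ is bounded above near $z_0$, hence extends subharmonically, and again tends to $-\infty$. So there are no zeros. By (10) we have $Q=0$, that is, $\|r\|=\|q\|$.

Put $v=\ln|\Phi|^2$, $g=|\nabla v|$, and
$$
\mu(\tau)=4\int_{v>\tau}|q|^2,\qquad\nu(\tau)=4\int_{v>\tau}|r|^2.
$$
These functions are nonincreasing with values in $[0,4\pi\theta]$. Let $\tau\ne0$ be a regular value in $(\inf v,\sup v)$. The set $\{v=\tau\}$ is a finite union of closed curves. Since $g=O(|z|^{-2})$, (8) gives $\int_{v=\tau}g\,ds=\mu-\nu$. Take one of these curves, $\Gamma$, and put $\ell=\int_\Gamma g\,ds$. Then
$$0<\ell\le\mu-\nu\le\min(\mu,\ 4\pi\theta-\nu).$$

With a suitable orientation of $\Gamma$, the unit quaternion $G=\Phi/|\Phi|$ satisfies $G_sG^{-1}=\frac i2g+\beta_sj$, where $\beta_s$ is the tangential component of $\beta$. The curve
$$\exp\Big(-\frac{\pi i}\ell\int_0^sg\Big)G(s)$$
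joins two antipodal points of the unit 3-sphere, so its length is at least $\pi$. Its squared speed is $(\frac12-\frac\pi\ell)^2g^2+|\beta_s|^2$. The Cauchy–Schwarz inequality with weight $g$ yields
$$
\pi^2\le\Big(\frac\ell2-\pi\Big)^2+\ell\int_\Gamma\frac{|\beta_s|^2}g\,ds.
$$
Since $|\beta_s|^2\le2(|q|^2+|r|^2)$, the coarea formula gives
$$4\pi-\ell\le4\int_\Gamma\frac{|\beta_s|^2}{g}\,ds\le-2(\mu'+\nu').$$
Hence
$$
1\le\frac{-2\mu'}{4\pi-\mu}+\frac{-2\nu'}{4\pi(1-\theta)+\nu}.
$$
By Sard's theorem this holds for almost all $\tau\in(\inf v,\sup v)$. Each term on the right is the derivative of a monotone function whose total increment is at most $-2\ln(1-\theta)$. So $\sup v-\inf v\le-4\ln(1-\theta)$, which is (14). ∎

**Lemma 5.** *If $q\in L^2$ and $\theta=\|q\|^2/\pi<1$, then $1-\bar\partial^{-1}qj$ is invertible on $L^4$, and the inverse has norm at most $C(1-\theta)^{-2}$.*

*Proof.* First let $q$ and $U=U_1+U_2j$ be smooth and compactly supported, and put $f=f_1+f_2j=\bar\partial U-qjU$. Fix $w$ with $U(w)\neq0$.

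Take $p\in C_c^\infty$ with $|p|\le|q|$. Let $a+bj$ be the solution of Lemma 4 for the potential $p$, multiplied on the right by a constant so that $(a,b)=(\bar U_1,\bar U_2)/|U|$ at $w$. By (14), $|a+bj|\le(1-\theta)^{-2}$ everywhere. With $Y=a\bar U_2-b\bar U_1$ we have
$$
\bar\partial(aU_1+bU_2)=af_1+bf_2+p\bar Y-qY.
$$
Apply the Cauchy–Pompeiu formula at $w$ and take the real part:
$$
|U(w)|=\frac1\pi\mathrm{Re}\int\frac{af_1+bf_2+(p-p_w)\bar Y}{w-z}\,d^2z,\qquad p_w=\bar q\,\frac{w-z}{\bar w-\bar z}.
$$
Choose $p$ to be $p_w$ cut off near $w$, and shrink the cutoff. The bound on $a+bj$ is uniform, so the last term disappears in the limit:
$$
|U(w)|\le\frac1{\pi(1-\theta)^2}\int\frac{|f(z)|}{|w-z|}\,d^2z.
$$
The Hardy–Littlewood–Sobolev inequality gives
$$
\|U\|_4\le C(1-\theta)^{-2}\|\bar\partial U-qjU\|_{4/3}. \tag{15}
$$
By density, (15) holds for $q\in L^2$ and all $U\in L^4$ with $\nabla U\in L^{4/3}$.

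Now let $U\in L^4$ and $W=U-\bar\partial^{-1}(qjU)$. Then $(\bar\partial-qj)(U-W)=qjW$, and (15) applied to $U-W$ gives $\|U\|_4\le C(1-\theta)^{-2}\|W\|_4$. The same bound holds for $\lambda q$ with $0\le\lambda\le1$. Invertibility follows by the method of continuity. ∎

**6.** We now introduce the spectral parameter $k$ and prove Theorems D and A. The idea is to continue the defocusing theory analytically in the coupling constant.

Let $e_k=e^{i(kz+\bar k\bar z)}$ and $\mathcal Fp(k)=\frac1{\pi i}\int e_kp\,d^2z$. The map $\mathcal F$ is unitary on $L^2$. Let $M$ be the Hardy–Littlewood maximal operator. The defocusing scattering transform is
$$
\mathcal Tq(k)=\frac1{2\pi i}\int e_k\bar q\,(m_++m_-)\,d^2z,\qquad\bar\partial m_\pm=\pm e_{-k}q\,\overline{m_\pm},\quad m_\pm\to1.
$$
We use three published facts.

(i) For $p\in L^2$ and almost every $k$,
$$\|\bar\partial^{-1}(e_kp)\|_4+\|\partial^{-1}(e_kp)\|_4\le C\|p\|^{1/2}(M\mathcal Fp(k))^{1/2}.$$
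This is [10, Corollary 2.2] together with its complex conjugate.

(ii) $\mathcal T$ extends to a continuous norm-preserving involution of $L^2$ [10, Theorem 1.2].

(iii) With $\omega=2(k^2+\bar k^2)$, the function $\mathcal T(e^{it\omega}\mathcal Tq_0)$ solves $iq_t+\Box q=4qL|q|^2$. See [9] for Schwartz data and [10, Theorem 1.4] for $L^2$ data. The factor $4$ appears because the unknown of [9] is $2q$; in [10] the equation is displayed with the coefficient of [9].

For independent $p,q\in L^2$, define operators on $L^4$ by
$$X_kf=\partial^{-1}\big(e_kp\,\bar\partial^{-1}(e_{-k}qf)\big).$$
They satisfy $\|X_k\|\le C\|p\|\|q\|$. Put $\varrho(p,q)=\sup_k\|(1-X_k)^{-1}\|$. By the Neumann series, the set $\mathcal U=\{\varrho<\infty\}$ is open. More precisely, if $\varrho$, $\|p\|$, $\|q\|$ are bounded on a set, then $\varrho$ is bounded on a neighbourhood of that set of uniform size.

On $\mathcal U$ define
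$$
F(p,q)(k)=\mathcal Fp(k)-\frac1{\pi i}\int\bar\partial^{-1}(e_kp)\,e_{-k}q\,(1-X_k)^{-1}\partial^{-1}(e_kp)\,d^2z.
$$
As in [10], fact (i) and Hölder's inequality give
$$
|F(p,q)|\le C\big(1+\varrho\|p\|\|q\|\big)M\mathcal Fp. \tag{16}
$$
On each complex line in $\mathcal U$, the function $F(p,q)(k)$ is holomorphic for almost every $k$, and (16) provides a local $L^2$ majorant. Hence $F:\mathcal U\to L^2$ is holomorphic.

For small Schwartz $q$, put $m_{1,2}=(m_+\pm m_-)/2$. Then
$$m_1=1+\bar\partial^{-1}(e_{-k}q\bar m_2),\qquad(1-X_k)\bar m_2=\partial^{-1}(e_k\bar q),$$
with $p=\bar q$ in $X_k$. Substituting into $\mathcal Tq$ and using the antisymmetry of the Cauchy kernel, we get $\mathcal Tq=F(\bar q,q)$. By continuity and homogeneity, there is an absolute constant $\varepsilon>0$ such that
$$
F(\bar s,\sigma s)=\sigma^{-1/2}\mathcal T(\sigma^{1/2}s)\qquad\text{for }0<\sigma\le\varepsilon,\ \|s\|^2<\pi. \tag{17}
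$$

Fix $q_0$ as in Theorem D and let $\Sigma=[-1,\varepsilon]$. We claim that
$$
\varrho(\bar s,\sigma s)\le C(1-\theta)^{-2}\qquad\text{for }\sigma\in\Sigma,\ \|s\|=\|q_0\|. \tag{18}
$$
For $\sigma\ge0$ this is the Neumann series. For $\sigma<0$ put $\tilde q=|\sigma|^{1/2}e_{-k}s$. Eliminating $a$ from the equation $(1-\bar\partial^{-1}\tilde qj)(a+bj)=\bar fj$ turns it into $(1-X_k)\bar b=f$. So (18) follows from Lemma 5.

By (18), $s_\sigma=F(\bar q_0,\sigma q_0)$ is holomorphic in $\sigma$ near $\Sigma$. The function $\|s_\sigma\|^2$ is real analytic on $\Sigma$. By (17) and (ii) it equals $\|q_0\|^2$ on $(0,\varepsilon]$, hence on all of $\Sigma$.

Put $s_\sigma^*=\overline{s_{\bar\sigma}}$ and
$$
q_\sigma(t)=F\big(e^{-it\omega}s_\sigma^*,\ \sigma e^{it\omega}s_\sigma\big).
$$
For $\sigma\in\Sigma$ the arguments have the form covered by (18). Thus $\varrho$ is bounded, uniformly in $t\in\mathbb R$, for $\sigma$ in a complex neighbourhood of $\Sigma$. There $q_\sigma(t)\in L^2$ is continuous in $t$ and holomorphic in $\sigma$.

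Since $\mathcal F(e^{-it\omega}s^*_\sigma)=e^{it\Box}\mathcal Fs^*_\sigma$, estimate (16), the maximal theorem and the Strichartz inequality give
$$
\|q_\sigma\|_{L^4(\mathbb R^3)}\le C(1-\theta)^{-2}\|s^*_\sigma\|. \tag{19}
$$
The pairings of $q_\sigma$ with test functions are holomorphic in $\sigma$. Being locally bounded in $L^4(\mathbb R^3)$, $q_\sigma$ is therefore holomorphic with values in that space.

For $0<\sigma\le\varepsilon$, (17), (ii) and (iii) show that
$$
q_\sigma(0)=q_0,\qquad(i\partial_t+\Box)q_\sigma=4\sigma q_\sigma L|q_\sigma|^2.
$$
The cubic term is a bounded real-trilinear map from $L^4(\mathbb R^3)$ to $L^{4/3}(\mathbb R^3)$. So both identities, the second in the sense of distributions, are real analytic in $\sigma\in\Sigma$. They persist at $\sigma=-1$, where the equation is (3). Together with (19) and the local theory, this proves Theorem D.

Now let $Q=0$ and $E<8\pi$. By (9), both solutions $q,q'$ of Section 3 have mass $E/8<\pi$. Theorem D and (8) give the bound of Theorem A on $\mathbb R^2\times I$. The blow-up criterion of [2] then forces $I=\mathbb R$. Theorem A is proved.

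**7.** Let us prove Theorem B. Let $\Phi$ be the gauge matrix of $S$. By (9), $\theta=\|q\|^2/\pi<1$.

Approximate $q(0)$ in $H^9$ by $q_n\in C_c^\infty$. The solutions $\Phi_n$ of Lemma 4 are uniformly bounded above and away from zero. From $\Phi_n-1=\bar\partial^{-1}(q_nj\Phi_n)$ and the Moser product inequality,
$$
\|\nabla^{m+1}\Phi_n\|\le C\big(\|\nabla^mq_n\|\,\|\Phi_n\|_\infty+\|q_n\|_\infty\|\nabla^m\Phi_n\|\big),\qquad1\le m\le9, \tag{20}
$$
while $\|\nabla\Phi_n\|\le C\|q_n\|\|\Phi_n\|_\infty$. A subsequence therefore converges locally to a solution of (7) with potential $q(0)$. The limit is bounded above and away from zero, and its gradient is in $H^9$.

This limit defines data in $\mathcal H$, with charge $0$ by (10) and energy $E-4\pi Q$ by (9). By Theorem A they generate a global solution $S^0$. Let $\Phi^0$ be its gauge matrix, started from the limit just found. By uniqueness for (3), the potential of $\Phi^0$ equals $q$ on $I$, so it extends $q$ to all times. By Section 4, $\Psi=(\Phi^0)^{-1}\Phi$ solves (12) for $S^0$, and $S=\Psi^{-1}S^0\Psi$.

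Let $T$ be a finite end of $I$, say $T>0$. By (13), $\Phi$ has polynomial growth uniformly on $[0,T)$. Then $\Phi_t$ and $\nabla^2\Phi$ are locally bounded up to time $T$. Hence $\Phi(t)\to\Phi(T)$ in $C^1_{\rm loc}$, and $\Phi(T)$ solves (7).

Suppose that $\Phi(T)$ has no zeros. Then $r(t)\to r(T)$ pointwise. For $t<T$ we have $\|r(t)\|^2=\pi(\theta+Q)$. By Fatou's lemma, $\|r(T)\|^2=\pi(\theta+Q')$ with $Q'\le Q$. We show that $Q'=Q$. Consider
$$
h=\ln|\Phi(T)|^2+\frac2\pi\int\ln\frac{|z-\zeta|}{1+|\zeta|}\,|q(\zeta,T)|^2d^2\zeta.
$$
The integral term is $(2\theta+o(1))\ln|z|$, because $|q|^2\in L^1\cap L^\infty$. The function $h$ is subharmonic and at most $C\ln(2+|z|)$. By (10), its circular means are $(2Q'+2\theta+o(1))\ln\rho$. In particular the circular means of $|h|$ are $O(\ln\rho)$.

Bound $h(z)$ by its Poisson integral over the circle of radius $|z|^{1+\delta}$, where the kernel is $1+O(|z|^{-\delta})$. Letting $\delta\to0$ gives $\limsup h(z)/\ln|z|\le2Q'+2\theta$. Thus $\Phi(T)=O(|z|^\gamma)$ for every $\gamma>Q'$. By (13) the same is true of $\Phi(0)$, and (10) yields $Q\le Q'$.

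Pointwise convergence and convergence of norms now give $r(t)\to r(T)$ in $L^2$. So $\{q'(t):0\le t<T\}$ is precompact in $L^2$, and $q'$ extends beyond $T$ with finite $L^4$ norm. By (8) and Theorem D, $\nabla S\in L^4(\mathbb R^2\times[0,T))$. This contradicts the blow-up criterion. Hence $\Phi(T)$, and with it $\Psi(T)$, has a zero. Theorem B is proved.

**8.** It remains to construct the singular solutions of Theorem C. By reflection we may take $Q\ge0$.

*The case $Q\ge2$.* Here polynomial vortices of the type found in [1] suffice. Take $q=V=0$ and
$$
\Phi=f+zj,\qquad f=e^{2i(t-t_0)\partial^2}(z^Q+z^2).
$$
The polynomial $f(0,t)$ has a simple zero at $t=t_0$. So for small $t_0>0$, $\Phi(0)$ has no zeros while $\Phi(t_0)$ vanishes at the origin. The data are rational, have charge $Q$ by (10), and have energy $4\pi Q$ by (9). Lemma 3 applies.

*The case $Q=1$.* Fix $p\in C_c^\infty(\mathbb C\setminus\{0\})$ with $\int pz^{-2}d^2z\neq0$. For small $\epsilon>0$, let $m$ be the solution of Lemma 4 with potential $\epsilon p$. It is holomorphic near $0$, and $m=1+\epsilon(\bar\partial^{-1}p)j+O(\epsilon^2)$ uniformly. Hence
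$$\partial m(0)=-\frac\epsilon\pi\Big(\int pz^{-2}d^2z\Big)j+O(\epsilon^2),$$
and $m(0)$, $\partial m(0)$ are independent over $\mathbb C$.

The function $zm$ solves (7) with the smooth potential $q_0=\epsilon pz/\bar z$. Let $\Phi^0$ be the gauge matrix of the global solution whose data are given by Lemma 4 for $q_0$. Put $\Psi_0=\Phi^0(0)^{-1}zm$.

For each quaternion $\lambda$ outside the null set $\Psi_0(\mathbb C)$, the function $zm-\Phi^0(0)\lambda$ solves (7) and has no zeros. Near infinity it is holomorphic and equals $z+O(1)$. So it defines data $S_\lambda\in\mathcal H$ with
$$Q=1,\qquad E=4\pi+8\epsilon^2\|p\|^2.$$

Choose one such value $\lambda_1$ and let $\Phi_1$ be the corresponding gauge matrix. For small $|t|$ it solves the same system (7), (11) as $\Phi^0$. So does $\Phi_*=\Phi_1+\Phi^0\lambda_1$, and $\Phi_*(0)=zm$. At $z=t=0$ we have $\Phi_*=0$ and
$$
\partial_x\Phi_*=m(0),\qquad\partial_y\Phi_*=im(0),\qquad\partial_t\Phi_*=4i\,\partial m(0).
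$$
These three vectors are independent over $\mathbb R$. Therefore $\Psi=(\Phi^0)^{-1}\Phi_*$ is injective near the origin of space-time.

By (14), $|\Psi_0(z)|\ge c|z|$. It follows that $\lambda=\Psi(0,t_0)$ lies outside $\Psi_0(\mathbb C)$ for small $t_0>0$. The function $\Phi^0(\Psi-\lambda)$ has no zeros at $t=0$ and vanishes at $(0,t_0)$. By Lemma 3, the solution with data $S_\lambda$ blows up at some time $T\le t_0$.

*The case $Q=0$.* For the solution just built, $q\in L^4(\mathbb R^3)$, so $q'\notin L^4(\mathbb R^2\times[0,T))$. The initial value $q_0'$ is in $H^9$, is $O(|z|^{-2})$, and has mass $\pi+\epsilon^2\|p\|^2$. By the Galilean invariance of (3), each $e_kq_0'$ also leads to blow-up at time $T$. We show that for large $k$ it is the potential of a field with zero charge.

Consider $P_kU=\bar\partial^{-1}(e_kq_0'jU)$ on bounded continuous functions. The map $z\mapsto q_0'(\cdot)/(z-\cdot)$ is continuous into $L^1$ and vanishes at infinity, so its range is precompact. Hence the functions $P_kU$, with $k\in\mathbb C$ and $\|U\|_\infty\le1$, are uniformly bounded and equicontinuous. Their products with the kernels $q_0'(\cdot)j/(z-\cdot)$ form a precompact subset of $L^1$.

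The Riemann–Lebesgue lemma is uniform on such sets, so $\|P_k1\|_\infty+\|P_k^2\|\to0$ as $k\to\infty$. For large $k$,
$$\Phi=(1-P_k^2)^{-1}(1+P_k1)$$
solves (7) with potential $e_kq_0'$, and $|\Phi-1|\le\frac12$. By (20), (10) and (9), it defines data in $\mathcal H$ with
$$Q=0,\qquad E=8\pi+8\epsilon^2\|p\|^2.$$
By Lemma 2 and uniqueness for (3), their solution cannot exist on $[0,T]$. Since $\epsilon$ is any small positive number, Theorem C is proved.

**9.** In summary, the bound (14) on the gauge matrix turns the dressing relations (4) into a description of all solutions of MI-II with $E-4\pi|Q|<8\pi$. The undressed solution is global, and singularities arise only from zeros of $\det K^{-1}$. Section 8 also provides smooth data for (3) that blow up with any mass slightly above $\pi$, so blow-up masses are not quantized. We have not treated the borderline case $Q=0$, $E=8\pi$. The model MI-I, whose linear problem is hyperbolic, is outside the scope of the method.
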